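# The exact heights of automorphism towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let κ be an infinite cardinal, and let $\varepsilon_\kappa$ be the least ordinal not in the E‑closure of $\mathcal P(\kappa)$. We prove in ZFC that the heights of the automorphism towers of centerless groups of cardinality κ are exactly the ordinals $\le\varepsilon_\kappa$. Thus $\tau_\kappa=\varepsilon_\kappa+1$. In particular, every projective ordinal is the height of the tower of a countable centerless group.

## 1. Introduction

The automorphism tower of a centerless group $G$ is given by $G_0=G$ and $G_{\alpha+1}=\operatorname{Aut}(G_\alpha)$, with unions at limits. Its height $\tau(G)$ is the least α with $G_{\alpha+1}=G_\alpha$. Let $\tau_\kappa$ be the least ordinal greater than $\tau(G)$ for all centerless $G$ of cardinality κ.

**Known lower bounds.**

- Thomas [T1] showed that every ordinal below $\kappa^+$ is a height.
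- Just, Shelah and Thomas [JST] forced much longer towers for uncountable κ.
- Shelah [Sh] proved in ZFC that $\tau_\kappa>2^\kappa$ when κ is a singular strong limit cardinal of uncountable cofinality. This cannot be proved for all κ, since consistently $\tau_\kappa<2^\kappa$ [T2].
- Halevi and Kaplan [HK] recently obtained height $\kappa^+$ for every κ. They note that for general κ they have no example of greater height.

**Known upper bounds.** Thomas and Felgner proved $\tau_\kappa<(2^\kappa)^+$ [T1, T2]. Kaplan and Shelah [KS] gave bounds in terms of definability over $\mathcal P(\kappa)$. Lücke [L] showed that $\tau_\kappa\le o(\mathbb A)+1$ for every admissible set $\mathbb A$ with $\mathcal P(\kappa)\in\mathbb A$, where $o(\mathbb A)=\mathbb A\cap\mathrm{Ord}$.

We determine the set of heights exactly. Let $\mathcal E$ be the least transitive set that has $\mathcal P(\kappa)$ as an element and is closed under the partial E‑recursive functions, whose definition is recalled in §2. Put
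$$\varepsilon_\kappa=\mathcal E\cap\mathrm{Ord}.$$

**Theorem.** For every infinite cardinal κ and every ordinal α, the following are equivalent.

1. $\alpha=\tau(G)$ for some centerless group $G$ of cardinality κ.
2. α is the height of the normalizer tower of a subgroup of size $\le\kappa$ in a closed subgroup of $\operatorname{Sym}(\kappa)$.
3. $\alpha\le\varepsilon_\kappa$.

In particular, $\tau_\kappa=\varepsilon_\kappa+1$.

**Corollary.** Let κ be infinite.

**(a)** The ordinal $\varepsilon_\kappa$ is closed under ordinal exponentiation. It exceeds the rank of every well‑founded relation definable with parameters over $(H(\kappa^+),\in)$. So $\kappa^++1$ and the ordinal power $(\kappa^+)^{\kappa^+}$ are heights of groups of size κ, and each projective ordinal $\boldsymbol\delta^1_n$ is the height of a countable group.

**(b)** We have $\varepsilon_\kappa>2^\kappa$ if $\mathcal P(\kappa)$ has a well‑order definable with parameters over $H(\kappa^+)$. The same holds if, for some regular uncountable $\mu\le\kappa$ with $2^\mu<2^\kappa$, there are $2^\kappa$ pairwise eventually different functions $\mu\to\kappa$. The latter case includes Shelah's theorem.

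**(c)** The well‑ordering number $\delta_\kappa$ of $L_{\kappa^+,\omega}$ is less than $\varepsilon_\kappa$.

**(d)** We have $\varepsilon_\kappa<o(\mathbb A)$ for every admissible set $\mathbb A$ with $\mathcal P(\kappa)\in\mathbb A$.

Shelah [Sh, §0] asked how $\tau_\kappa$ compares with $\delta_\kappa$ and with its analogue $\tau'_\kappa$ for normalizer towers. The Theorem and (c) give $\delta_\kappa<\tau'_\kappa=\tau_\kappa$ for all κ. By (d), our upper bound is always strictly below the admissible bound.

**Method.** Section 3 computes the level of an element of the tower E‑recursively. For the lower bound we use normalizer towers as clocks. Section 4 builds a clock that compares two other clocks and branches on the result. Sections 5 and 6 show that suitably definable systems of $2^\kappa$ clocks can be run starting from a group of size κ. Section 7 simulates E‑recursion by such a system.

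The reduction to normalizer towers and the use of wreath products come from [T1, JST, HT]. Section 3 uses the types of [KS] and refines the closure argument behind the admissible bound. The series of modules in Lemma 5.1 is a time‑dependent version of the one in [HK].

## 2. Preliminaries

Fix an infinite cardinal κ. Sums and products of ordinals are ordinal operations.

### Pairs

A *pair* is $\mathbf P=(\Gamma,H)$ with $H\le\Gamma$. Its normalizer tower is given by $N_0(\mathbf P)=H$ and $N_{\alpha+1}(\mathbf P)=N_\Gamma(N_\alpha(\mathbf P))$, with unions at limits. Its *height* $\operatorname{ht}\mathbf P$ is the least α with $N_{\alpha+1}=N_\alpha$. Its *time* $\|\mathbf P\|$ is the least α with $N_\alpha=\Gamma$, or ∞ if there is none. A time other than ∞ equals the height.

We use three elementary facts.

**(P1)** Normalizer towers commute with taking preimages under epimorphisms.

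**(P2)** In a restricted direct sum of pairs the tower is computed coordinatewise. So its height and time are the suprema of those of the summands.

**(P3)** Let $T$ act on an abelian group $M$, let $T_0\le T$, and let $M_0\le M$ be $T_0$‑invariant. The normalizer of $M_0\rtimes T_0$ in $M\rtimes T$ is
$$\{v:(s-1)v\in M_0\text{ for all }s\in T_0\}\rtimes\big(N_T(T_0)\cap\operatorname{Stab}_T(M_0)\big).$$

To see (P3), suppose that $vt$ normalizes $M_0\rtimes T_0$. Then $t$ normalizes its image $T_0$ in $T$ and stabilizes its intersection $M_0$ with $M$. So $t$ normalizes it, and hence so does $v$. Now use $vsv^{-1}=(v-sv)s$.

Call an ordinal *realizable* if it satisfies clause 2 of the Theorem.

**Fact 2.1** ([JST, Lemma 1.8]; in this form, [HK, Fact 2.1]). Every realizable ordinal is $\tau(G)$ for some centerless group $G$ of cardinality κ.

In this paper a *prodiscrete* group is a closed subgroup of a product of at most κ discrete groups, each of size $\le\kappa$. A topological group with an open prodiscrete subgroup of index $\le\kappa$ is isomorphic to a closed subgroup of $\operatorname{Sym}(\kappa)$. Indeed, its action on the cosets of a base of at most κ open subgroups is a topological embedding. The image is closed because the group is complete in its two‑sided uniformity.

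### E‑recursion

The partial E‑recursive functions $\{e\}$, for $e<\omega$, act on arbitrary sets. They are defined inductively by Normann's schemes [N]. The index $e$ codes the scheme and its numerical parameters, and $\bar x=(x_1,\dots,x_n)$.

1. $\{e\}(\bar x)=x_i$.
2. $\{e\}(\bar x)=x_i\setminus x_j$.
3. $\{e\}(\bar x)=\{x_i,x_j\}$.
4. $\{e\}(\bar x)\simeq\bigcup_{y\in x_1}\{c\}(y,x_2,\dots,x_n)$.
5. $\{e\}(\bar x)\simeq\{c\}(\{d_1\}(\bar x),\dots,\{d_m\}(\bar x))$.
6. $\{e\}(c,\bar x,\bar y)\simeq\{c\}(\bar x)$, for $c<\omega$.

A computation converges when all the computations on its right side have converged.

We use the standard closure properties [N; Sa, Chapter X]. These functions include the rudimentary functions, and hence $\Delta_0$‑separation. They are closed under definition by cases and under replacement $x\mapsto\{f(y):y\in x\}$. They satisfy the recursion theorem, so they are closed under recursion along well‑founded relations.

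In particular, $H(\kappa^+)\in\mathcal E$. To see this, compute Gödel's pairing function on κ, and from it $\mathcal P(\kappa\times\kappa)$. Separate out the well‑founded relations, and take the union of the ranges of their Mostowski collapses.

## 3. The upper bound

**Proposition 3.1.** If $G$ is centerless and $|G|\le\kappa$, then $\tau(G)\le\varepsilon_\kappa$.

*Proof.* Let $G_\infty$ be the last group of the tower, and let $F=G*\langle x\rangle$ with $\langle x\rangle$ infinite cyclic. We may assume $G,F\in H(\kappa^+)$. All computations below use $G$, $F$ and $H(\kappa^+)$ as parameters.

For a homomorphism $f:G\to G_\infty$ and $h\in G_\infty$, let $\operatorname{tp}_f(h)$ be the kernel of the homomorphism $F\to G_\infty$ that extends $f$ and sends $x$ to $h$. Omit $f$ when it is the inclusion. By [KS, §3], the map $\operatorname{tp}$ is injective on $G_\infty$, and $N_{G_\infty}(G_\beta)=G_{\beta+1}$ for all β. Identify each $h$ with $\operatorname{tp}(h)\in H(\kappa^+)$.

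*Step 1: the function $\alpha\mapsto(G_\alpha,\cdot)$ is E‑recursive.* Only the successor step needs attention. If $\pi\in\operatorname{Aut}(G_\alpha)$ and $f=\pi{\restriction}G$, then $\operatorname{tp}_f(h')=\operatorname{tp}(\pi^{-1}h')$. Hence
$$\pi=\{(h,h')\in G_\alpha^2:\operatorname{tp}_f(h')=\operatorname{tp}(h)\}.$$
Every homomorphism $f:G\to G_\alpha$ belongs to $H(\kappa^+)$. So we compute $\operatorname{Aut}(G_\alpha)$ by forming this relation for each such $f$ and keeping the relations that are automorphisms. We then find the type of each automorphism by evaluating words, and transfer composition to the set of types.

*Step 2: computing levels.* For $g\in G_\infty$, let $\ell(g)$ be the least α with $g\in G_\alpha$. For $\sigma=\pm1$ and $a\in G$, put $f_\sigma(a)=g^{-\sigma}ag^\sigma$. The maps $f_\sigma$ are computable from $g$, because
$$\operatorname{tp}(f_\sigma(a))=\{w(x):w(x^{-\sigma}ax^\sigma)\in\operatorname{tp}(g)\}.$$
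Moreover,
$$\operatorname{tp}_{f_\sigma}(h)=\operatorname{tp}(g^\sigma hg^{-\sigma}).$$
The left side can be computed in any $G_\beta$ that contains $h$ and $f_\sigma[G]$.

By the recursion theorem there is a partial E‑recursive function $r$ that behaves as follows. If $g\in G_0$, it returns 0. Otherwise it computes
$$\beta_0=\sup\{r(f_\sigma(a)):a\in G,\ \sigma=\pm1\},$$
$$\beta_{n+1}=\sup\big(\{\beta_n\}\cup\{r(\operatorname{tp}_{f_\sigma}(h)):h\in G_{\beta_n},\ \sigma=\pm1\}\big),$$
evaluating the types in $G_{\beta_n}$. It then returns $(\sup_n\beta_n)+1$.

We show $r(g)=\ell(g)$ by induction on $\ell(g)$. Suppose $\ell(g)=\alpha+1$. Since $g$ normalizes $G_\alpha$, induction on $n$ shows that all the recursive calls are made on elements of $G_\alpha$ and that $\beta_n\le\alpha$. Let $\beta=\sup_n\beta_n$. We have $g^\sigma G_{\beta_n}g^{-\sigma}\le G_{\beta_{n+1}}$ for both signs, so $g$ normalizes $G_\beta$. Thus $g\in G_{\beta+1}$, and $\beta=\alpha$.

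Each $g\in G_\infty$ lies in $\mathcal E$, so $\ell(g)=r(g)\in\mathcal E$. Therefore $G_\infty=G_{\varepsilon_\kappa}$. ∎

## 4. Clocks

For a set $X$, write $\Gamma^{(X)}$ for the group of finitely supported functions $X\to\Gamma$. The next lemma lets us impose constraints of the form "stay inside $L_i$ until time $t_i$".

**Lemma 4.1.** Let $D_0\le\Delta$. For each $i$ in an index set, let $D_0\le L_i\le\Delta$, and let $\mathbf P_i=(\Gamma_i,H_i)$ have time $t_i<\infty$. Let $o_i$ be the trivial coset in $\Delta/L_i$, and put
$$B=\bigoplus_i\Gamma_i^{(\Delta/L_i)},\qquad B_\alpha=\{b\in B:b(o_i)\in N_\alpha(\mathbf P_i)\text{ for all }i\}.$$
Let Δ act on $B$ by permuting coordinates. Define
$$D_{\alpha+1}=N_\Delta(D_\alpha)\cap\bigcap_{t_i>\alpha}L_i,$$
with unions at limits. Then the tower of $B_0\rtimes D_0$ in $B\rtimes\Delta$ has α‑th term $B_\alpha\rtimes D_\alpha$.

*Proof.* By induction, $D_\alpha\le L_i$ whenever $\alpha\le t_i$. So the $D_\alpha$ increase, and $D_\alpha$ and $D_{\alpha+1}$ normalize $B_\alpha$. The $B_\alpha$ are continuous at limits because supports are finite. It remains to compute the normalizer of $B_\alpha D_\alpha$.

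Suppose that $bd$ normalizes it. Then $d$ normalizes $D_\alpha$, and $bd$ normalizes $B_\alpha$. The coordinates at which $B_\alpha$ has a proper projection are exactly the $o_i$ with $t_i>\alpha$. So $d$ fixes each of them, and $d\in D_{\alpha+1}$. It follows that $b$ normalizes $B_\alpha$, that is, $b\in B_{\alpha+1}$.

Conversely, $D_{\alpha+1}$ normalizes $B_\alpha D_\alpha$. If $b\in B_{\alpha+1}$ and $d\in D_\alpha$, then $bdb^{-1}d^{-1}$ is an element of $B$ that is trivial at each $o_i$ with $t_i>\alpha$. It therefore lies in $B_\alpha$. So $B_{\alpha+1}$ also normalizes $B_\alpha D_\alpha$. ∎

Given any pairs $\mathbf P_1=(\Gamma_1,H_1)$, $\mathbf P_2=(\Gamma_2,H_2)$ and $\mathbf S=(\Delta,K)$, define a pair $C(\mathbf P_1,\mathbf P_2,\mathbf S)$. Its group is
$$\big(\Gamma_1^{(\Delta)}\times\Gamma_2^{(\Delta/K)}\big)\rtimes\Delta,$$
and its subgroup is $\{(f_1,f_2,1):f_1(1)\in H_1,\ f_2(K)\in H_2\}$.

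**Lemma 4.2.** Suppose $\alpha=\|\mathbf P_1\|$ and $\beta=\|\mathbf P_2\|$ are ordinals and $\Delta\ne1$. Then
$$\|C(\mathbf P_1,\mathbf P_2,\mathbf S)\|=\begin{cases}\alpha+1&\text{if }\beta\le\alpha,\\ \beta+\|\mathbf S\|&\text{if }\alpha<\beta.\end{cases}$$

*Proof.* Apply Lemma 4.1 with $D_0=L_1=1$ and $L_2=K$. We have $D_t=1$ for $t\le\alpha$, and $B_t=B$ exactly when $t\ge\max(\alpha,\beta)$. If $\beta\le\alpha$, then $D_{\alpha+1}=N_\Delta(1)=\Delta$. If $\alpha<\beta$, then $D_t=K$ for $\alpha<t\le\beta$, and $D_{\beta+\gamma}=N_\gamma(\mathbf S)$ for all γ. ∎

The first case applies even when $\|\mathbf S\|=\infty$. This will let us ignore divergent computations on a branch that is not taken.

Let $\mathbf 0$ be the trivial pair and let $\mathbf Z=(\mathbb Z/2,1)$. Their times are 0 and 1. The pair $C(\mathbf 0,\mathbf P,\mathbf Z)$ has time $\|\mathbf P\|+1$ whenever $\|\mathbf P\|<\infty$. Using (P2) at limits, we recover a known fact:

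$$\text{Every }t<\kappa^+\text{ is the time of a pair whose group has size}\le\kappa.\tag{4.1}$$

## 5. Reducing large pairs to size κ

Put $\Theta=\kappa\cdot\kappa+\kappa+1$, an ordinal below $\kappa^+$.

**Lemma 5.1.** Let $Q$ be prodiscrete and let $S\le Q$ be closed. Let $V$ be a product of at most κ finite continuous $\mathbb F_3Q$‑modules. Let $e_\beta$, for $\beta<\kappa$, be commuting continuous $Q$‑endomorphisms of $V$. Let $J$ be the union of the kernels of the products $\prod_{\beta\in u}e_\beta$, for finite $u\subseteq\kappa$. Then $\Theta+\operatorname{ht}(V\rtimes Q,J\rtimes S)$ is realizable.

*Proof.* Define $J_\alpha$ like $J$, using only finite $u\subseteq\alpha$. This is an increasing continuous chain with
$$J_0=0,\qquad J_{\beta+1}=e_\beta^{-1}J_\beta,\qquad J_\kappa=J.$$
We build a tower that produces these subspaces in turn.

*Step 1: a directed graph.* For $\alpha\le\kappa$, put $\theta_\alpha=\kappa\alpha+\alpha$. Then $\Theta=\theta_\kappa+1$, and $\theta_\beta+1<\kappa\alpha$ whenever $\beta<\alpha$.

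The vertices are the pairs $(\alpha,\xi)$ with $\alpha\le\kappa$ and $\theta_\alpha\le\xi<\Theta$, together with a top vertex $(\kappa,\Theta)$. The vertex $(\alpha,\xi)$ will store $J_\alpha$ until time ξ. The arrows are

- $(\alpha,\xi)\to(\alpha,\eta)$ for $\theta_\alpha\le\eta<\xi$, labelled by the identity of $V$;
- $(\alpha,\theta_\alpha)\to(\beta,\kappa\alpha+\beta)$ for $\beta<\alpha$, labelled by $e_\beta$.

The second coordinate strictly decreases along arrows. Assign activation times by
$$a(0,0)=0,\qquad a(\alpha,\theta_\alpha)=\kappa\alpha+1\quad(\alpha>0),\qquad a(\alpha,\xi)=\theta_\alpha+1\quad(\xi>\theta_\alpha).$$
These times are at most Θ, are never limit ordinals, and do not increase along arrows. A vertex $y$ is *active at time $t$* if $a(y)\le t$.

*Step 2: a series of modules.* Let $M$ be the product of one copy of $V$ for each vertex, with $Q$ acting diagonally. For a path $p$ of positive length from $x$ to $y$, let $e_p$ be the product of its labels. Define $\hat p\in\operatorname{End}(M)$ by letting $\hat pv$ have value $e_pv_x$ at $y$ and value 0 elsewhere.

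The $\hat p$ span a nonunital $\mathbb F_3$‑algebra $\mathfrak A$ of size $\le\kappa$ that commutes with $Q$. Each element of $\mathfrak A$ is nilpotent, because it involves finitely many paths of an acyclic graph. Let $\mathfrak A_t$ be spanned by those $\hat p$ whose last vertex is active at time $t$. Since activation times do not increase along arrows, $\mathfrak A_t$ is a two‑sided ideal. So $T=1+\mathfrak A$ is a group, and the $T_t=1+\mathfrak A_t$ form a continuous chain of normal subgroups with $T_\Theta=T$.

Define
$$M_0=0,\qquad M_{t+1}=\{v:\mathfrak A_tv\subseteq M_t\},$$
with unions at limits. By induction these subspaces increase and are invariant under $\mathfrak A$ and $Q$. Let $M_t(x)\le V$ be the intersection of $M_t$ with the copy of $V$ at $x$. Then
$$M_{t+1}=\prod_xM_{t+1}(x),\qquad M_{t+1}(x)=\bigcap_{p:\,x\to y,\ a(y)\le t}e_p^{-1}M_t(y),\tag{5.1}$$
where $p$ ranges over paths. If all out‑neighbours of $x$ are active at time $t$, it suffices to use single arrows, because $M_t$ is $\mathfrak A$‑invariant.

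We claim:

- **(i)** $M_t(\alpha,\xi)=V$ for $t>\xi$.
- **(ii)** $M_{\theta_\alpha}(\alpha,\theta_\alpha)=J_\alpha$.
- **(iii)** $M_t(\alpha,\xi)=J_\alpha$ for $\theta_\alpha<t\le\xi$.

Statement (i) follows from (5.1) by induction on ξ. We prove (ii) and (iii) together by induction on α.

Statement (ii) is trivial for $\alpha=0$. Otherwise let $\beta<\alpha$ and $t=\kappa\alpha+\beta$. All out‑neighbours $(\gamma,\kappa\alpha+\gamma)$ of $(\alpha,\theta_\alpha)$ are active at time $t$. At that time they carry $V$ if $\gamma<\beta$, by (i), and $J_\gamma$ if $\beta\le\gamma<\alpha$, by (iii). Hence
$$M_{\kappa\alpha+\beta+1}(\alpha,\theta_\alpha)=\bigcap_{\beta\le\gamma<\alpha}e_\gamma^{-1}J_\gamma=J_{\beta+1}.$$
This gives (ii): take $\beta+1=\alpha$ if α is a successor, and take the union over β if α is a limit.

For (iii), let $\xi>\theta_\alpha$. Among the vertices reachable from $(\alpha,\xi)$, those active at time $\theta_\alpha$ are $(\alpha,\theta_\alpha)$ and vertices with second coordinate below $\theta_\alpha$. So (i) and (ii) give $M_{\theta_\alpha+1}(\alpha,\xi)=J_\alpha$.

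Continue by induction on $t$, for all $\xi\ge t$ at once. Limits are immediate. If $\theta_\alpha<t<\xi$, then all out‑neighbours $(\alpha,\eta)$ of $(\alpha,\xi)$ are active at time $t$. They carry $V$ if $\eta<t$ and $J_\alpha$ if $t\le\eta<\xi$. Thus $M_{t+1}(\alpha,\xi)=J_\alpha$, and the claim is proved.

By (5.1), (i) and (iii),
$$M_\Theta=\{v\in M:v_{\rm top}\in J\}.\tag{5.2}$$

*Step 3: the tower.* Let $\Delta=M\rtimes(T\times Q)$, with $T$ discrete, and let $D_0=T_0$. Let $U$ range over a base at 1 consisting of at most κ open normal subgroups of $Q$. Then $\bigcap U=1$ and $\bigcap SU=S$. Apply Lemma 4.1 with the following constraints, using clocks from (4.1).

| Subgroup | Time |
|---|---|
| $M\rtimes(T_{s+1}\times Q)$, for each $s<\Theta$ | $s+1$ |
| $M\rtimes(T\times U)$, for each $U$ | $\theta_\kappa$ |
| $M\rtimes(T\times SU)$, for each $U$ | $\Theta$ |

By (P3), the normalizer of $M_t\rtimes T_t$ in Δ is $M_{t+1}\rtimes(T\times Q)$. Induction therefore gives
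$$D_t=M_t\rtimes T_t\quad(t\le\theta_\kappa),\qquad D_\Theta=M_\Theta\rtimes(T\times S).$$
Also $B_\Theta=B$, while $B_t\ne B$ for $t<\Theta$.

No path ends at the top vertex, so $T$ leaves that coordinate unchanged. Keeping only that coordinate and the $Q$‑component defines an epimorphism $B\rtimes\Delta\to V\rtimes Q$. By (5.2), $B_\Theta\rtimes D_\Theta$ is the preimage of $J\rtimes S$. By (P1),
$$\operatorname{ht}(B\rtimes\Delta,B_0\rtimes D_0)=\Theta+\operatorname{ht}(V\rtimes Q,J\rtimes S).$$

There are at most κ constraints, and each is an open subgroup of index $\le\kappa$. So $|B|\le\kappa$, and Δ acts continuously on the discrete group $B$. The topological group $B\rtimes\Delta$ has the open prodiscrete subgroup $M\rtimes Q$, of index $\le\kappa$. Finally, $|B_0\rtimes D_0|\le\kappa$. So the height is realizable. ∎

Call a subset of a Hausdorff space a *K‑set* if it is a union of at most κ compact sets.

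**Proposition 5.2.** Let $P=\prod_{j<\kappa}P_j$ be a product of finite groups, and let $H\le\Gamma\le P$ be subgroups that are K‑sets. Then $\Theta+2+\operatorname{ht}(\Gamma,H)$ is realizable.

*Proof.* Write $\Gamma_0=\Gamma$ and $\Gamma_1=H$. For $i=0,1$, choose a family $\mathcal K_i$ of at most κ nonempty compact sets with union $\Gamma_i$. We may assume that it contains $\{1\}$ and is closed under products.

*Step 1: each $\Gamma_i$ is the stabilizer of a subspace.* For finite $d\subseteq\kappa$, put $P_d=\prod_{j\in d}P_j$. Let
$$Y=\{(d,p):d\subseteq\kappa\text{ finite},\ p\in P_d\}.$$
The group $P$ acts on $Y$ by left translation, and hence acts on the ring $\Lambda=\mathbb F_3^Y$. A *cone* is a set $Y_d=\{(d',p)\in Y:d'\supseteq d\}$. Cones are $P$‑invariant and closed under finite intersections. Let $I$ be the ideal of functions that vanish on some cone.

For compact $K\subseteq P$, let $\chi_K\in\Lambda$ be the indicator function of the set of all $(d,g{\restriction}d)$ with $g\in K$. The following are immediate:

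- $g\chi_K=\chi_{gK}$;
- $\chi_K\chi_{K'}=\chi_K$ if $K\subseteq K'$;
- $\chi_{\{1\}}\notin I$;
- $\chi_K\chi_{\{g\}}\in I$ if $g\notin K$, because $K$ is closed.

Put
$$W_i=\{v\in\Lambda:\chi_Kv\in I\text{ for all }K\in\mathcal K_i\}.$$
If $g\in\Gamma_i$ and $K\in\mathcal K_i$, then $g^{-1}K$ is contained in a member of $\mathcal K_i$. So for $v\in W_i$ we have $\chi_K\cdot gv=g(\chi_{g^{-1}K}v)\in I$. Thus $\Gamma_i$ stabilizes $W_i$. If $g\notin\Gamma_i$, then $\chi_{\{g\}}\in W_i$, but $g^{-1}\chi_{\{g\}}=\chi_{\{1\}}\notin W_i$. Hence
$$\operatorname{Stab}_P(W_i)=\Gamma_i.\tag{5.3}$$

*Step 2: the data for Lemma 5.1.* Let $X$ be the discrete $\mathbb F_3$‑space with basis $b_{i,K}$, for $i<2$ and $K\in\mathcal K_i$. Define functionals $\lambda_i$ on $X$ by $\lambda_i(b_{j,K})=\delta_{ij}$. Put $A=X^Y$. Applying $\lambda_i$ pointwise gives maps $\lambda_i:A\to\Lambda$.

Let $Q=(A\rtimes P)\times\langle\iota\rangle$, where ι has order 2. This group is prodiscrete, being closed in $\prod_d(X^{P_d}\rtimes P_d)\times\langle\iota\rangle$. It acts on $V=\Lambda^4$ as follows: $P$ acts diagonally, and for $a\in A$,
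$$a(v_0,z_0,v_1,z_1)=(v_0,\ z_0+\lambda_0(a)v_0,\ v_1,\ z_1+\lambda_1(a)v_1),$$
$$\iota(v_0,z_0,v_1,z_1)=(-v_0,-z_0,v_1,z_1).$$
Then $V$ is the product of the finite continuous modules $(\mathbb F_3^{P_d})^4$. Let the $e_\beta$ be the multiplications by the indicator functions of the cones, so that $J=I^4$.

Let $S\le A$ be spanned by the elements $\chi_Kb_{i,K}$. Evaluation at the unique point of $Y$ with $d=\emptyset$ sends $\chi_Kb_{i,K}$ to $b_{i,K}$, so it is injective on $S$. Hence $S$ is discrete, and therefore closed.

If $g\in P$ normalizes $S$, then $\chi_{\{g\}}b_{0,\{1\}}\in S$. The same evaluation shows that this element equals $\chi_{\{1\}}b_{0,\{1\}}$, so $g=1$. Thus $N_Q(S)=A\times\langle\iota\rangle$.

*Step 3: the tower of $J\rtimes S$ in $V\rtimes Q$.* By (P3),
$$N_1=(W_0\times\Lambda\times W_1\times\Lambda)\rtimes(A\times\langle\iota\rangle).$$
By (P1), we may now factor out $A$ and the coordinates $z_0,z_1$. The ambient group becomes $\Lambda^2\rtimes(P\times\langle\iota\rangle)$, and $N_1$ becomes $(W_0\times W_1)\rtimes\langle\iota\rangle$.

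In characteristic 3 we have $(\iota-1)(v_0,v_1)=(v_0,0)$. So (P3) and (5.3) give
$$N_2=(W_0\times\Lambda)\rtimes(H\times\langle\iota\rangle),$$
and then, by induction,
$$N_{2+\alpha}=(W_0\times\Lambda)\rtimes\big(N_\alpha(\Gamma,H)\times\langle\iota\rangle\big).$$
The first two steps are proper, since $\iota\notin N_0$ and $W_1\ne\Lambda$. So the height is $2+\operatorname{ht}(\Gamma,H)$. Now apply Lemma 5.1. ∎

## 6. Clocks described by languages

Let $R$ be the closure, under formal finite tuples, of the disjoint union of $\mathcal P(\kappa)$ and κ. Give $\mathcal P(\kappa)$ the product topology of $\{0,1\}^\kappa$, and give κ the discrete topology. The elements of $R$ of a fixed shape form a finite product of these two spaces. Give $R$ the sum topology over the countably many shapes.

Let $\Sigma=R\sqcup\{\mathsf a,\mathsf b,\mathsf c\}$, and let $\Sigma^*=\bigsqcup_n\Sigma^n$ be the space of finite words.

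Each of these spaces, and each finite product of them, is a topological sum of at most κ compact zero‑dimensional spaces of weight $\le\kappa$. In such spaces, open sets and closed sets are K‑sets. K‑sets are closed under unions of size $\le\kappa$, finite intersections, finite products, and continuous images and preimages. In particular, they are closed under existential quantification.

A *language* is a set $L\subseteq\Sigma^*$. For $s\in\Sigma$, put $L_s=\{w:sw\in L\}$. Let $\mathbf Z_L$ be $\mathbf Z$ if $L$ contains the empty word, and $\mathbf 0$ otherwise.

**Lemma 6.1.** There are pairs $\mathbf P(L)$, one for each language $L$, with the following properties.

1. The group of $\mathbf P(L)$ is trivial exactly when $L=\emptyset$.
2. $\displaystyle \mathbf P(L)\cong\mathbf Z_L\oplus C\big(\mathbf P(L_{\mathsf a}),\mathbf P(L_{\mathsf b}),\mathbf P(L_{\mathsf c})\big)\oplus\bigoplus_{r\in R}\mathbf P(L_r)$.
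3. If $L$ is a K‑set, then $\Theta+2+\operatorname{ht}\mathbf P(L)$ is realizable.

*Proof.* An *embedding* $(\Gamma,H)\to(\Gamma',H')$ is an injective homomorphism under which the preimage of $H'$ is $H$. It induces an equivariant injection $\Gamma/H\to\Gamma'/H'$. Extending finitely supported functions by 1, we see that $C$ is functorial for embeddings. It also commutes with directed unions, because each element involves only finitely many coordinates and values. Direct sums have both properties too.

Put $\mathbf P(\emptyset)=\mathbf 0$, which is consistent with (2). For nonempty finite $L$, define $\mathbf P(L)$ by (2), using recursion on the greatest length of a word in $L$.

The same recursion defines nontrivial generators $g_w$, for $w\in L$. The empty word gives the generator of $\mathbf Z_L$. The element $g_{sw}$ is the copy of $g_w\in\mathbf P(L_s)$, placed at the trivial coset if $s$ is $\mathsf a$ or $\mathsf b$. These elements generate the group because, in the definition of $C$, the group Δ is transitive on both sets of coordinates.

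Inclusions of finite languages induce embeddings that preserve the $g_w$. For arbitrary $L$, let $\mathbf P(L)$ be the direct limit over the finite sublanguages of $L$. Properties (1) and (2) follow. Every $\mathbf P(L)$ embeds in $\mathbf P(\Sigma^*)=(\Gamma^*,H^*)$.

For (3), let permutations σ of $R$ act letterwise on words, fixing $\mathsf a,\mathsf b,\mathsf c$. By the same recursion, σ induces isomorphisms $\mathbf P(L)\to\mathbf P(\sigma L)$ with $g_w\mapsto g_{\sigma w}$. So for fixed signs $k_1,\dots,k_n$, the set
$$\{(w_1,\dots,w_n):g_{w_1}^{k_1}\cdots g_{w_n}^{k_n}\in H^*\}\tag{6.1}$$
is a union of $\operatorname{Sym}(R)$‑orbits. An orbit is specified by the lengths of the words, the positions of $\mathsf a,\mathsf b,\mathsf c$, and finitely many equations and inequations between the other letters. So there are countably many orbits, and each is a K‑set. Hence (6.1) is a K‑set.

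Consider the locally constant maps from $\Sigma^*$ into finite symmetric groups that equal 1 outside a compact set. There are at most κ of them, since $\Sigma^*$ has at most κ compact open subsets. Together they give a continuous map from $\Sigma^*$ to a product $P$ of κ finite groups.

Any map from a finite subset of $\Sigma^*$ to a finite symmetric group extends to one of these maps. Since free groups are residually finite, the map $\Sigma^*\to P$ therefore extends to an embedding of the free group on $\Sigma^*$.

Let $\Gamma\le P$ be the free subgroup generated by $L$. The assignment $w\mapsto g_w$ maps Γ onto the group of $\mathbf P(L)$. Let $H\le\Gamma$ be the preimage of the distinguished subgroup. Since $L$ and the sets (6.1) are K‑sets, Γ and $H$ are countable unions of continuous images of K‑sets. So they are K‑sets. By (P1), $\operatorname{ht}(\Gamma,H)=\operatorname{ht}\mathbf P(L)$, and Proposition 5.2 applies. ∎

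Write $\|L\|=\|\mathbf P(L)\|$. Let $\mathbf 1$ be the language consisting of the empty word, and define
$$[A,B,D]=\mathsf aA\cup\mathsf bB\cup\mathsf cD,\qquad A^+=[\emptyset,A,\mathbf 1].$$
Note that $A^+$ is never empty. By Lemma 6.1 and (P2), we have $\|\emptyset\|=0$ and $\|\mathbf 1\|=1$, and for $I\subseteq R$,
$$\Big\|\bigcup_{r\in I}rA^r\Big\|=\sup_{r\in I}\|A^r\|.\tag{6.2}$$
If $\|A\|,\|B\|<\infty$ and $D\ne\emptyset$, then Lemma 4.2 gives
$$\|[A,B,D]\|=\begin{cases}\|A\|+1&\text{if }\|B\|\le\|A\|,\\ \|B\|+\|D\|&\text{if }\|A\|<\|B\|.\end{cases}\tag{6.3}$$
In particular, $\|A^+\|=\|A\|+1$.

The *terminating* languages form the least class with the following properties.

- It contains $\emptyset$ and $\mathbf 1$.
- It contains $\bigcup_{r\in I}rA^r$ whenever it contains every $A^r$.
- It contains $[A,B,D]$ whenever it contains $A$ and $B$, the language $D$ is nonempty, and either $\|B\|\le\|A\|$ or it contains $D$.

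Every terminating language has time $<\infty$.

**Lemma 6.2.** If $L$ is a terminating K‑set and $\alpha\le\|L\|$, then some K‑set $L'$ has time exactly α.

*Proof.* Use induction on the generation of $L$, noting that each $L_s$ is a K‑set. We may assume $\alpha<\|L\|$ and $\alpha>0$. If $L=\bigcup_rrA^r$, then $\alpha\le\|A^r\|$ for some $r$, and the induction hypothesis applies.

Suppose $L=[A,B,D]$. If $\alpha\le\max(\|A\|,\|B\|)$, the induction hypothesis again applies. Otherwise $\|A\|<\|B\|$, and $\alpha=\|B\|+\gamma$ with $0<\gamma<\|D\|$. By induction there is a K‑set $D'$ with time γ. Take $L'=[A,B,D']$. ∎

## 7. Simulating E‑recursion

### Boolean networks

A *network* assigns to each node $x\in R$ one instruction: $\neg y$, or $y\wedge z$, or $\bigvee I$, where $y,z\in R$ and $I\subseteq R$. We write, for example, $x=\neg y$. Truth values are assigned inductively by the following rules.

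- Once $y$ has a value, $\neg y$ receives the opposite value.
- Once $y$ is false, $y\wedge z$ is false, whether or not $z$ has a value. Once $y$ is true and $z$ has a value, $y\wedge z$ receives the value of $z$.
- Once all members of $I$ have values, $\bigvee I$ receives their disjunction.

A node *converges* if it receives a value. A *K‑network* is one in which the three relations "$x=\neg y$", "$x=y\wedge z$" and "$y$ is a disjunct of $x$" are K‑sets.

**Lemma 7.1.** For every K‑network there are languages $U_x$ and $V_x$, for $x\in R$, such that the relations $w\in U_x$ and $w\in V_x$ are K‑sets, and the following hold for every convergent $x$.

1. $U_x$ and $V_x$ are terminating.
2. $x$ is true if and only if $\|U_x\|<\|V_x\|$.
3. If $x=y\wedge z$ and $y$ is true, then $\|U_x\|\ge\|U_z\|$. If $y$ is a disjunct of $x$, then $\|U_x\|>\|U_y\|$.

*Proof.* Use the following equations.

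| Instruction of $x$ | $U_x$ | $V_x$ |
|---|---|---|
| $\neg y$ | $V_y^+$ | $U_y^{++}$ |
| $y\wedge z$ | $[U_y,V_y,U_z^+]$ | $[U_y,V_y,V_z^+]$ |
| $\bigvee I$ | $\bigcup_{y\in I}yU_y^+$ | $\bigcup_{y\in I}y[U_y,V_y,U_x^+]$ |

They reduce membership of a word to membership of shorter words. So they define $U_x$ and $V_x$ for all $x$, convergent or not. Induction on word length shows that the two membership relations are K‑sets.

We verify (1)–(3) by induction on convergence, using (6.2) and (6.3).

If $x=\neg y$, then $\|U_x\|<\|V_x\|$ is equivalent to $\|V_y\|\le\|U_y\|$, as required.

Suppose $x=y\wedge z$. If $y$ is false, both languages are terminating with time $\|U_y\|+1$, regardless of $z$. If $y$ is true, then $z$ converges, and the two times are $\|V_y\|+\|U_z\|+1$ and $\|V_y\|+\|V_z\|+1$. These compare as $\|U_z\|$ and $\|V_z\|$ do.

Suppose $x=\bigvee I$. Then $U_x$ is terminating with time $u=\sup_{y\in I}(\|U_y\|+1)$, and hence $V_x$ is terminating. A false disjunct $y$ contributes time $\|U_y\|+1\le u$ to $V_x$. A true disjunct contributes $\|V_y\|+u+1>u$. This proves (2).

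Statement (3) follows from the times just computed. ∎

### A network for sets

A *name* is a finite expression built from constants by the formal operations $e[t_1,\dots,t_n]$, for $e<\omega$. The constants are $\check\xi$ for $\xi<\kappa$, $\dot a$ for $a\subseteq\kappa$, and $\mathbf p$. Their values are ξ, $a$ and $\mathcal P(\kappa)$, respectively. Put
$$\operatorname{val}(e[t_1,\dots,t_n])\simeq\{e\}(\operatorname{val}t_1,\dots,\operatorname{val}t_n).$$
Coded by tagged tuples, the names form a K‑set in $R$.

We now define a network. The node $\operatorname{Mem}(t,s)$ will say that $s$ belongs to a list of names for the elements of $\operatorname{val}t$. The variables $s,t,u$ range over all names, including those without a value. Put
$$\begin{aligned}
\operatorname{In}(s,t)&=\bigvee_u\big(\operatorname{Mem}(t,u)\wedge\operatorname{Eq}(s,u)\big),\\
\operatorname{Sub}(s,t)&=\neg\bigvee_u\big(\operatorname{Mem}(s,u)\wedge\neg\operatorname{In}(u,t)\big),\\
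\operatorname{Eq}(s,t)&=\operatorname{Sub}(s,t)\wedge\operatorname{Sub}(t,s),\\
\operatorname{Rk}(t)&=\bigvee_s\big(\operatorname{Mem}(t,s)\wedge\operatorname{Rk}(s)\big).
\end{aligned}$$

For a constant $t$, let $\operatorname{Mem}(t,s)$ test the following syntactic condition:

- if $t=\check\eta$, that $s=\check\xi$ for some $\xi<\eta$;
- if $t=\dot a$, that $s=\check\xi$ for some $\xi\in a$;
- if $t=\mathbf p$, that $s=\dot a$ for some $a$.

For $t=e[\bar t]$, define $\operatorname{Mem}(t,s)$ according to the scheme coded by $e$:

1. $\operatorname{Mem}(t_i,s)$.
2. $\operatorname{Mem}(t_i,s)\wedge\neg\operatorname{In}(s,t_j)$.
3. The syntactic condition "$s$ is $t_i$ or $t_j$".
4. $\bigvee_u\big(\operatorname{Mem}(t_1,u)\wedge\operatorname{Mem}(c[u,t_2,\dots,t_n],s)\big)$.
5. $\operatorname{Mem}(c[d_1[\bar t],\dots,d_m[\bar t]],s)$.
6. For $t=e[t_0,t_1,\dots,t_n,\dots]$, the formula $\bigvee_{k<\omega}\big(\operatorname{Eq}(\check k,t_0)\wedge\operatorname{Mem}(k[t_1,\dots,t_n],s)\big)$.

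To turn these formulas into instructions, introduce one node for each subformula, coded as a tagged tuple of its parameters. A formula that is just another node is a one‑term disjunction. A syntactic condition is $\bigvee\{\top\}$ if it holds and $\bigvee\emptyset$ otherwise, where $\top=\neg\bigvee\emptyset$. All unused or ill‑formed nodes get the instruction $\bigvee\emptyset$.

This is a K‑network. Indeed, there are countably many clauses. Each uses only continuous manipulations of tuples, the K‑set of names, and the closed relations of syntactic equality, $\xi<\eta$ and $\xi\in a$.

Let $\operatorname{list}(t)=\{s:\operatorname{Mem}(t,s)\text{ is true}\}$. Inductively, call a name $t$ *good* if

- $\operatorname{val}t$ is defined, and $\operatorname{Mem}(t,s)$ converges for every name $s$;
- every member of $\operatorname{list}(t)$ is good;
- $\operatorname{val}t=\{\operatorname{val}s:s\in\operatorname{list}(t)\}$.

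**Lemma 7.2.** Every element of $\mathcal E$ is the value of a good name.

*Proof.* The constants $\check\xi$ are good by induction on ξ. Hence so are the $\dot a$ and $\mathbf p$.

For good $s$ and $t$, the node $\operatorname{Eq}(s,t)$ converges, and it is true exactly when $\operatorname{val}s=\operatorname{val}t$. This follows from extensionality, by induction on the larger of the two ranks. By the rule for ∧, the only further Eq‑nodes that must converge are those comparing a member of $\operatorname{list}(s)$ with a member of $\operatorname{list}(t)$. It follows that $\operatorname{In}(s,t)$ also converges, and is true exactly when $\operatorname{val}s\in\operatorname{val}t$.

Next, suppose that $\{e\}(\bar x)$ converges and that $\bar t$ are good names for $\bar x$. We show that $t=e[\bar t]$ is good. The proof is by induction on the computation, for all choices of $\bar t$ at once.

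In schemes 1, 2 and 3, the list of $t$ is, respectively,
$$\operatorname{list}(t_i),\qquad\{s\in\operatorname{list}(t_i):\operatorname{val}s\notin\operatorname{val}t_j\},\qquad\{t_i,t_j\}.$$
In scheme 4, the names $c[u,t_2,\dots,t_n]$ with $u\in\operatorname{list}(t_1)$ are good by induction, and $\operatorname{list}(t)$ is the union of their lists. In scheme 5, induction shows first that each $d_j[\bar t]$ is good, and then that $c[d_1[\bar t],\dots,d_m[\bar t]]$ is good. This name has the same list and value as $t$. In scheme 6, only $k=\operatorname{val}t_0$ passes the Eq‑test. For that $k$, the name $k[t_1,\dots,t_n]$ is good by induction and has the same list and value as $t$.

In schemes 4 and 6, all the remaining disjuncts have a false first conjunct. So in every case each $\operatorname{Mem}(t,s)$ converges, and $t$ is good.

Thus the values of good names form a transitive set that has $\mathcal P(\kappa)$ as an element and is closed under the partial E‑recursive functions. This set includes $\mathcal E$. ∎

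**Lemma 7.3.** If $t$ is good, then $\operatorname{Rk}(t)$ converges and $\|U_{\operatorname{Rk}(t)}\|\ge\operatorname{rank}(\operatorname{val}t)$.

*Proof.* Use induction on the rank. For $s\notin\operatorname{list}(t)$, the corresponding disjunct of $\operatorname{Rk}(t)$ is false. For $s\in\operatorname{list}(t)$, it converges by induction. So $\operatorname{Rk}(t)$ converges. Lemma 7.1(3) then gives
$$\|U_{\operatorname{Rk}(t)}\|>\|U_{\operatorname{Rk}(s)}\|\ge\operatorname{rank}(\operatorname{val}s)$$
for every $s\in\operatorname{list}(t)$. ∎

## 8. Proofs of the main results

**Proof of the Theorem.** Fact 2.1 gives 2 ⇒ 1, and Proposition 3.1 gives 1 ⇒ 3. We prove 3 ⇒ 2.

If $\alpha<\kappa^+$, use (4.1) and give the group the discrete topology.

Suppose $\kappa^+\le\alpha<\varepsilon_\kappa$. By Lemma 7.2, α has a good name $t$. By Lemmas 7.1 and 7.3, $U_{\operatorname{Rk}(t)}$ is a terminating K‑set with time at least α. Lemma 6.2 gives a K‑set with time exactly α. By Lemma 6.1, $\Theta+2+\alpha$ is realizable. This ordinal equals α, because $\Theta+2<\kappa^+\le\alpha$.

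Finally, let
$$L=\bigcup_{t\text{ a name}}t\,U_{\operatorname{Rk}(t)}.$$
This is a K‑set, and $\mathbf P(L)$ is the direct sum of the pairs $\mathbf P(U_{\operatorname{Rk}(t)})$. By (P2) and Lemmas 7.1–7.3, its height is at least $\varepsilon_\kappa$. So Lemma 6.1 gives a realizable ordinal $\ge\varepsilon_\kappa$. By the implication 2 ⇒ 3, that ordinal is exactly $\varepsilon_\kappa$. ∎

**Proof of the Corollary.**

**(a)** Ordinal exponentiation is E‑recursive. A relation definable over $H(\kappa^+)$ belongs to $\mathcal E$ by $\Delta_0$‑separation. If it is well‑founded, its rank is computed by recursion and so belongs to $\mathcal E$. Apply this to $(\kappa^+,\in)$. For $\kappa=\omega$, apply it also to the disjoint union of all well‑founded $\boldsymbol\Sigma^1_n$ relations, indexed by their codes. This union is projective and has rank at least $\boldsymbol\delta^1_n$.

**(b)** The first case follows from (a). In the second case, eventual strict domination $<^*$ on ${}^\mu\kappa$ is well‑founded, because μ is regular and uncountable. It is definable over $H(\kappa^+)$.

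At most $2^\mu$ members of the given family have the same $<^*$‑rank. Suppose instead that $f_\alpha$, for $\alpha<(2^\mu)^+$, are distinct members of equal rank. For $\alpha<\beta$ there is $i<\mu$ with $f_\alpha(i)>f_\beta(i)$, since otherwise eventual difference would give $f_\alpha<^*f_\beta$. Colour $\{\alpha,\beta\}$ by such an $i$. The Erdős–Rado theorem then gives an infinite decreasing sequence of ordinals, a contradiction.

So $2^\kappa$ distinct ranks occur, and (a) gives $\varepsilon_\kappa>2^\kappa$.

If κ is a singular strong limit of cofinality $\mu>\omega$, choose an increasing sequence $(\kappa_i)_{i<\mu}$ cofinal in κ and injections $c_i:\mathcal P(\kappa_i)\to\kappa$. The functions $i\mapsto c_i(a\cap\kappa_i)$, for $a\subseteq\kappa$, form the required family.

**(c)** We use the usual tree argument for bounding $\delta_\kappa$. Suppose every model of $\psi\in L_{\kappa^+,\omega}$ is well‑ordered by $<$. We may take ψ to lie in a Skolemized fragment $\Phi\in H(\kappa^+)$. Consider the tree of Φ‑types of finite decreasing sequences in Skolemized models of ψ, ordered by extension.

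An infinite branch would give an ill‑founded model of ψ, as a direct limit of Skolem hulls. So the tree is well‑founded. By induction on γ, the type of a sequence ending in the γ‑th element of a model has rank at least γ.

By the Löwenheim–Skolem theorem, the disjoint union of all well‑founded trees of this form is definable over $H(\kappa^+)$. By (a), a single $\rho<\varepsilon_\kappa$ bounds the order types of the models of all such ψ. Hence $\delta_\kappa\le\rho+2<\varepsilon_\kappa$.

**(d)** This is Moschovakis's argument with divergence witnesses [M]. Admissible sets are closed under E‑recursion, so $\mathcal E\subseteq\mathbb A$. Suppose $o(\mathbb A)=\varepsilon_\kappa$.

The network of §7 is definable over $H(\kappa^+)$, so it belongs to $\mathbb A$. By Σ‑collection, every convergent node receives its value at a stage below $o(\mathbb A)$. Thus convergence and truth are $\Sigma_1$ over $\mathbb A$.

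A node diverges exactly when it begins an infinite sequence in which each node is followed by one of its arguments, where the second argument of $y\wedge z$ may be used only if $y$ is true. All such sequences lie in $H(\kappa^+)$. So divergence is also $\Sigma_1$ over $\mathbb A$, by Σ‑collection.

Hence the set of convergent nodes belongs to $\mathbb A$, and their stages of convergence are bounded below $\varepsilon_\kappa$. But for good $t$, the node $\operatorname{Rk}(t)$ converges no earlier than stage $\operatorname{rank}(\operatorname{val}t)$. This contradicts Lemma 7.2. ∎
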